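\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}

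\title[Aggregation with rough transport noise]{A zero--one law for blow-up of aggregation equations with rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Without diffusion, every localized solution of the aggregation equation with attractive potential $|x|^a/a$, $2-d\leq a<2$, blows up in finite time. We determine when stirring by a random incompressible flow prevents this. The flow is Kraichnan's: white in time, with spatial H\"older exponent $\al\in(0,1)$. It preserves mass and positivity, and no diffusion or damping is added. For $0<a<2$ we prove a zero--one law, valid for every noise strength and every bounded datum with finite fourth moment. The solution is almost surely global if $\al<a/2$, and it almost surely blows up if $\al>a/2$. At $\al=a/2$, small masses are global and large masses blow up. For $a\leq0$, which includes the Newtonian potential in every dimension $d\ge2$, strong noise of any exponent $\al<1$ gives global bounded solutions with high probability, but never with probability one.
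\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The aggregation equation
\begin{equation}\label{eq:agg}
\partial_t\theta+\dv(\theta\,K\ast\theta)=0,\qquad K(x)=-|x|^{a-2}x,\qquad x\in\R^d,\ d\geq2,
\end{equation}
describes a density $\theta\geq0$ of particles that attract each other through the potential $|x|^a/a$, or $\log|x|$ if $a=0$. Throughout, $2-d\leq a<2$. At the lower endpoint the potential is Newtonian, and \eqref{eq:agg} is the Patlak--Keller--Segel model with the diffusion removed. The upper endpoint is where finite-time collapse ceases. In this range, every nonzero bounded density of compact support becomes unbounded in finite time; see \cite{BCL,BLR,BLL}.

Rosenzweig and Staffilani \cite{RS} asked whether noise can restore global existence for such equations. Building on \cite{BNSW}, they showed that the It\^o term $\nu(1+|\nabla|^s)\theta\,\dot W$ does so with quantified probability, for Gevrey data whose size is controlled by $\nu^2$. The long-time behavior was studied in \cite{ARS}. This noise does not represent a motion of the particles. It does not conserve mass, and the argument breaks down in the Stratonovich interpretation, as \cite{RS} points out.

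The natural noise for a density is transport by a random incompressible flow. In the presence of molecular diffusion, such noise delays Keller--Segel blow-up \cite{FGL1,FGL2} and can suppress it with high probability \cite{KT}, as suitable deterministic flows do \cite{KX}. Criteria for blow-up to persist are given in \cite{MT}. In the positive results, the flow creates small scales and the diffusion removes them. Without diffusion, a smooth flow may achieve nothing: for the Newtonian potential, $\dot\theta=|S^{d-1}|\theta^2$ along characteristics whatever smooth incompressible flow is added, so the blow-up time is unchanged. This leaves the following form of the question in \cite{RS}.

\begin{ques}\label{ques}
Can random incompressible transport, with no diffusion, prevent blow-up for \eqref{eq:agg}? When does it do so with probability one?
\end{ques}

\subsection{Problem formulation}
We use Kraichnan's model of a turbulent velocity \cite{Kr,LJR}. Fix an exponent $\al\in(0,1)$, a strength $\ka>0$ and a correlation length $\ell>0$. Set
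\begin{equation}\label{eq:cov}
\Q(z)=\int_{\R^d}e^{ik\cdot z}q(k)P_k\,dk,\qquad q(k)=c_{d,\al}\,\ka\,\ell^d\jp{\ell k}^{-d-2\al},\qquad P_k=\I-\frac{k\otimes k}{|k|^2},
\end{equation}
where $\jp{k}=(1+|k|^2)^{1/2}$ and $c_{d,\al}$ is chosen so that $\Q(0)=2\ka\I$. On a filtered probability space satisfying the usual conditions, let $W$ be an $(\F^t)$-Wiener process with $\E[W^t(x)\otimes W^{t'}(y)]=(t\wedge t')\Q(x-y)$. It is divergence free, and locally H\"older continuous in $x$ of every order below $\al$. We study
\[
d\theta+\dv(\theta\,K\ast\theta)\,dt+\nabla\theta\cdot\circ\,dW=0.
\]
Write $W=\sum_j\sigma_jB_j$, where $(\sigma_j)$ is any orthonormal basis of the reproducing kernel Hilbert space of $\Q$ and the $B_j$ are independent Brownian motions. As usual for this noise \cite{CM,GGM}, the equation is defined by its It\^o form
\begin{equation}\label{eq:spde}
d\theta+\dv(\theta\,K\ast\theta)\,dt+\sum_j\dv(\sigma_j\theta)\,dB_j=\ka\Delta\theta\,dt .
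\end{equation}
The Laplacian here is the It\^o--Stratonovich correction. In the $L^2$ energy balance it is cancelled exactly by the quadratic variation.

\begin{defn}
Let $\mu(f)=\int\jp{x}^4|f|\,dx$ and $\|f\|_*=\|f\|_{L^\infty}+\mu(f)$. A \emph{datum} is a function $\theta^0\geq0$ with $\|\theta^0\|_*<\infty$ and mass $M=\int\theta^0>0$. A \emph{solution} up to a finite stopping time $\tau$ is a nonnegative adapted process on $[0,\tau]$, continuous in $H^{-1}$, with $\sup_{t\leq\tau}\|\theta^t\|_*<\infty$ almost surely, which satisfies \eqref{eq:spde} in the sense of distributions.
\end{defn}

By Proposition \ref{prop:lwp} below, each datum generates a pathwise unique maximal solution on a random interval $[0,T^*)$. It conserves mass, and $\limsup_{t\uparrow T^*}\|\theta^t\|_{L^\infty}=\infty$ if $T^*<\infty$.

\subsection{Statement of main results}
For potentials that grow at infinity, Question \ref{ques} has a sharp answer.

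\begin{thm}\label{thm:main}
Let $d\geq2$, $0<a<2$, $0<\al<1$ and $\ka,\ell>0$, and let $\theta^0$ be any datum.
\begin{enumerate}
\item[(i)] If $\al<a/2$, then $T^*=\infty$ almost surely. Moreover, $\sup_{t\geq0}\E\|\theta^t\|_{L^\infty}^n<\infty$ for every $n\geq1$.
\item[(ii)] If $\al>a/2$, then $T^*<\infty$ almost surely.
\item[(iii)] If $\al=a/2$, there are constants $0<M_-\leq M_+<\infty$, depending only on $d,a$, such that $T^*=\infty$ almost surely when $M<M_-\ka\ell^{-a}$, and $T^*<\infty$ almost surely when $M>M_+\ka\ell^{-a}$.
\end{enumerate}
\end{thm}

The second theorem treats the remaining potentials. The case $d=2$, $a=0$ is the diffusionless Keller--Segel equation that motivates \cite{RS}.

\begin{thm}\label{thm:sing}
Let $d\geq2$, $2-d\leq a\leq0$, $0<\al<1$ and $\ka,\ell>0$. For a datum $\theta^0$, set
\[
r_0=\Big(\frac{M}{\|\theta^0\|_{L^\infty}}\Big)^{1/d},\qquad \la_0=\frac{\ka}{Mr_0^a}\jp{\ell/r_0}^{-2\al}.
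\]
There is $C=C(d,a,\al)$ such that, with probability at least $1-C\la_0^{-(1-\al)/(4d)}$,
\[
T^*=\infty,\qquad \sup_{t\geq0}\|\theta^t\|_{L^\infty}\leq2\|\theta^0\|_{L^\infty},\qquad\lim_{t\to\infty}\|\theta^t\|_{L^\infty}=0.
\]
On the other hand, $\P(T^*<\infty)>0$ for every datum and all $\ka,\ell$.
\end{thm}

We know of no earlier result in which transport noise prevents blow-up for an aggregation equation without diffusion. In contrast with \cite{RS}, Theorem \ref{thm:main}(i) holds with probability one, for arbitrarily weak noise, and for data of any size with no smoothness.

\begin{remark}
The threshold compares two time scales. A cluster of mass $M$ and diameter $r\ll\ell$ collapses in time $r^{2-a}/M$, while the flow pulls it apart in time $r^{2-2\al}\ell^{2\al}/\ka$. The same exponents govern deterministic aggregation with fractional diffusion of order $2-2\al$ \cite{BKL,LS}. When $a>0$, the attraction also confines the mass at large scales. The density then has infinitely many chances to collapse, which is why no noise strength helps in part (ii). When $a\leq0$, it can disperse first.
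\end{remark}

\begin{remark}
The global existence proofs do not use the sign of $K$. For $a>2-d$ they apply unchanged to $\mathbb{M}K$, with $\mathbb{M}$ any constant matrix, and so to the conservative and mixed flows considered in \cite{RS}.
\end{remark}

\begin{remark}
Our solutions are bounded weak solutions, a class in which \eqref{eq:agg} blows up. One should not expect them to be smooth, since the noise is not. We do not know whether one can take $M_-=M_+$, and we do not treat the super-Coulombic range $a<2-d$.
\end{remark}

\subsection{Comments on proof}
Rough transport noise dissipates negative Sobolev norms in expectation. This was found by Coghi and Maurelli \cite{CM} and developed in \cite{GGM,BGM}. It leads to $L^\infty$ smoothing for passive scalars \cite{DGP} and for active scalars with divergence-free velocity \cite{GLP}. In those active scalar equations the $L^p$ norms cannot grow in the absence of forcing, whereas their growth is the whole difficulty here. Our proof has three steps.

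First, we prove a form of the dissipation estimate with no error term, which is uniform under rescaling. It follows from superharmonicity in dimension $d+2$, a shift of dimension familiar from the K\'arm\'an--Howarth equation. Combined with commutator estimates of modulated-energy type \cite{Ser}, it gives local well-posedness. It also gives a deterministic time during which $\|\theta\|_{L^\infty}$ at most doubles.

Second, a stochastic De Giorgi iteration, in the spirit of \cite{HWW,DG}, shows that by the end of this time the norm has with high probability been halved, provided the noise dominates at the current length scale. Thus $\log\|\theta\|_{L^\infty}$ is controlled by a random walk. When $\al<a/2$, this walk drifts downward at all high levels.

Third, for blow-up we use the pair moment of order $2-a$. Symmetrization over triples of points, a device used for Keller--Segel in \cite{FT}, shows that attraction decreases this moment at a rate bounded below by a constant. When $\al>a/2$, concentrated densities therefore collapse. To reach a concentrated state from an arbitrary one, we change measure so that finitely many noise modes become fast Ornstein--Uhlenbeck processes. We then remove their effect with a perturbed test function, a classical tool of diffusion approximation \cite{PSV}. A recurrence argument raises the probability of blow-up to one.

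\subsection{Organization of article}
Section \ref{sec:pre} contains the dissipation estimate, and Section \ref{sec:lwp} the local theory. The global existence statements are proved in Section \ref{sec:glob}, and the blow-up statements in Section \ref{sec:blow}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Time is written as a superscript. We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, and write $\|\cdot\|_p$ for the $L^p$ norm and $\jp{f,g}$ for the $L^2$ pairing. Constants $c,C>0$ depend only on $d,a,\al$ unless we say otherwise. We fix
\begin{equation}\label{eq:param}
\ga=d+a\in[2,d+2),\qquad s=\frac{1-\al}{2},\qquad p=\max\Big\{\frac ds,\frac{2d}{2-a}\Big\},\qquad\la=\ka\jp{\ell}^{-2\al}.
\end{equation}
We also set
\[
[f]^2=(2\pi)^{-d}\int|\xi|^2\jp{\xi}^{2s-2}|\hat f(\xi)|^2d\xi,\qquad\text{so that}\qquad\|f\|_{H^s}^2\leq[f]^2+\|f\|_2^2 .
\]

The reproducing kernel Hilbert space of $\Q$ consists of the divergence-free fields in $H^{d/2+\al}$, with squared norm a constant multiple of $\int|\hat\sigma|^2/q$. Since $\sum_j\sigma_j(x)\otimes\sigma_j(y)=\Q(x-y)$,
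\begin{equation}\label{eq:iso}
\sum_j\Big|\int\sigma_j\cdot F\,dx\Big|^2=\int q(k)|P_k\hat F(k)|^2dk\leq2\ka\|F\|_1^2 .
\end{equation}
Directly from \eqref{eq:cov},
\begin{equation}\label{eq:tail}
\int_{|k|\geq R}q(k)\,dk\geq c\la R^{-2\al}\quad(R\geq1),\qquad|\Q(0)-\Q(z)|\leq C\ka\min\{1,|z|/\ell\}^{2\al}.
\end{equation}

From the variational theory of SPDEs we use two facts \cite[Theorems 4.2.4 and 4.2.5]{LR}. A bounded, coercive linear equation in a Gelfand triple $V\subset H\subset V^*$ has a unique solution in $C_tH\cap L^2_tV$. It\^o's formula for $\|\cdot\|_H^2$ holds for a process in $L^2_{\omega,t}V$ with drift in $L^2_{\omega,t}V^*$ and square-integrable Hilbert--Schmidt noise coefficient in $H$.

\subsection{Dissipation of negative norms}
For $N\geq1$, let $G_N=(1-N^{-2}\Delta)^{-1}$, with symbol $m_N(\xi)=(1+|\xi|^2/N^2)^{-1}$. Its kernel, also denoted by $G_N$, is even and positive with integral one. The It\^o drift that the noise and its correction contribute to $\jp{f,G_Nf}$ is $-\Dc_N(f)$, where
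\[
\Dc_N(f)=-2\ka\jp{\Delta f,G_Nf}-\sum_j\jp{\dv(\sigma_jf),G_N\dv(\sigma_jf)}.
\]
Both terms are bounded quadratic forms on $L^2$.

\begin{lemma}\label{lem:diss}
For $f\in L^2$ and $N\ge1$, we have $\Dc_N(f)\geq0$. Moreover,
\begin{equation}\label{eq:diss}
\Dc_1(f)\geq c\la\big(\|f\|_{H^{-\al}}^2-\|f\|_{H^{-1}}^2\big),\qquad\sum_{N=1,2,4,\dots}N^{-2s}\Dc_N(f)\geq c\la[f]^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:iso} together with $P_k(\xi-k)=P_k\xi$ and $\int q(k)|P_k\xi|^2dk=2\ka|\xi|^2$. As in \cite{GGM}, this gives $\Dc_N(f)=(2\pi)^{-d}\int F_N|\hat f|^2d\xi$ with
\[
F_N(\xi)=\int q(k)|P_k\xi|^2\big(m_N(\xi)-m_N(\xi-k)\big)dk .
\]
We claim that each sphere $|k|=\text{const}$ contributes a nonnegative amount. Let $\vartheta$ be the angle between $k$ and $\xi$. Surface measure gives the weight $\sin^{d-2}\vartheta\,d\vartheta$, and $|P_k\xi|^2=|\xi|^2\sin^2\vartheta$. The resulting weight $\sin^d\vartheta\,d\vartheta$ is that of a sphere in $\R^{d+2}$. The weighted mean of $m_N(\xi-k)$ is therefore an ordinary spherical mean of the radial function $m_N$ in $\R^{d+2}$, about a point of modulus $|\xi|$. There $m_N$ is superharmonic, because $d\geq2$ and
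\[
\Delta_{\R^{d+2}}\frac1{1+r^2}=\frac{8r^2-2(d+2)(1+r^2)}{(1+r^2)^3}<0 .
\]
This proves the claim.

Let $R=\max\{N,|\xi|\}$. If $|k|\geq3R$, then $|\xi-k|\geq2R$, and so $m_N(\xi-k)\leq\frac25m_N(\xi)$. Keeping only these spheres and using \eqref{eq:tail}, we get
\[
F_N(\xi)\geq c\la|\xi|^2m_N(\xi)\max\{N,|\xi|\}^{-2\al}.
\]
The case $N=1$ gives the first inequality in \eqref{eq:diss}. For the second, keep for each $\xi$ only the dyadic $N$ with $N\leq\jp{\xi}<2N$, and note that $-2\al-2s=2s-2$.
\end{proof}

\section{Local well-posedness}\label{sec:lwp}
To a height $H>0$ we associate a length, a time and an effective noise strength:
\begin{equation}\label{eq:scales}
r(H)=\Big(\frac MH\Big)^{1/d},\qquad\ts(H)=T_0\frac{r(H)^{2-a}}{M},\qquad\la(H)=\frac{\ka}{Mr(H)^a}\jp{\ell/r(H)}^{-2\al}.
\end{equation}
The constant $T_0=T_0(d,a,\al)\in(0,1]$ is fixed below. This section proves the following.

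\begin{prop}\label{prop:lwp}
For every datum there are stopping times $\tau_n\uparrow T^*$ and a process $\theta$ of mass $M$ on $[0,T^*)$ which is a solution up to each $\tau_n$. Almost surely, the following hold.
\begin{enumerate}
\item[(a)] If $T^*<\infty$, then $\limsup_{t\uparrow T^*}\|\theta^t\|_\infty=\infty$.
\item[(b)] Any solution up to a stopping time $\tau$ with the same datum has $\tau<T^*$ and agrees with $\theta$.
\item[(c)] For given $t$ and $H$, if $t<T^*$ and $\|\theta^t\|_\infty\leq H$, then $t+\ts(H)<T^*$ and $\theta\leq2H$ on $[t,t+\ts(H)]$.
\end{enumerate}
\end{prop}

We shall work at unit scale. In the situation of (c), set $r=r(H)$ and
\begin{equation}\label{eq:rescale}
\tilde\theta^{t'}(x)=H^{-1}\theta^{t+t'r^{2-a}/M}(rx).
\end{equation}
Then $\tilde\theta^0\leq1$ has mass one. The process $\tilde\theta$ solves \eqref{eq:spde} with $(\ka,\ell)$ replaced by $(\ka M^{-1}r^{-a},\ell/r)$, so the parameter $\la$ in \eqref{eq:param} becomes $\la(H)$.

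Call a random datum \emph{normalized} if it is $\F^0$-measurable, $0\leq\theta^0\leq1$, $\int\theta^0=1$, and $\mu(\theta^0)$ is bounded by some constant. Conditioning on an event in $\F^t$ does not affect the future increments of $W$. Results for normalized data therefore apply to \eqref{eq:rescale}, after a countable partition according to the size of $\mu(\theta^t)$. In the same way they apply at stopping times with countably many values.

\subsection{The linear equation}
A \emph{coefficient of size $R$} on $[0,T]$ is a progressively measurable $\rho\geq0$ with $\|\rho^t\|_1+\|\rho^t\|_\infty\leq R$ and $\E\int_0^T\mu(\rho^t)^2dt<\infty$. Its velocity $b=K\ast\rho$ satisfies
\begin{equation}\label{eq:b}
\|\dv b\|_\infty+\|\nabla b\|_p\leq A_0R,\qquad|b(x)|\leq CR\jp{x}+\int\jp{y}\rho(y)\,dy,
\end{equation}
with $A_0=A_0(d,a,\al)$. Indeed, if $a>2-d$, then $|\nabla K|\leq C|x|^{a-2}$ is integrable on the unit ball and belongs to $L^p\cap L^\infty$ outside it. In this case $\nabla b$ is even bounded. If $a=2-d$, then $\dv b=-|S^{d-1}|\rho$ and the Calder\'on--Zygmund inequality applies.

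The field $b$ is bounded when $a\leq1$, and we then put $b^\nu=b$ for $0<\nu\leq1$. When $a>1$, we obtain $b^\nu$ by truncating each component of $b$ at $\pm1/\nu$. After enlarging $A_0$, the bounds \eqref{eq:b} hold for $b^\nu$ too, and $|b^\nu-b|\leq\nu|b|^2$. We set $T_0=\min\{1,\log2/(3A_0)\}$.

\begin{lemma}\label{lem:visc}
Let $\theta^0$ be normalized and let $\rho$ be a coefficient of size $3$ on $[0,T_0]$. The equation
\begin{equation}\label{eq:visc}
d\theta+\dv(b^\nu\theta)\,dt+\sum_j\dv(\sigma_j\theta)\,dB_j=(\ka+\nu)\Delta\theta\,dt
\end{equation}
has a unique solution $\theta=\theta_\nu\in C_tL^2\cap L^2_tH^1$. It satisfies $0\leq\theta\leq2$, $\int\theta=1$, $\nu\int_0^{T_0}\|\nabla\theta\|_2^2dt\leq C$, and
\begin{equation}\label{eq:mom}
\E\sup_{t'\leq t}\mu(\theta^{t'})^2\leq C_1\Big(1+\int_0^t\E\mu(\rho^{t'})^2dt'\Big),
\end{equation}
where $C_1$ may depend on $\ka$ and $\theta^0$, but not on $\nu$ or $\rho$. If $\Phi$ is smooth, with $\Phi(0)=0$ and $\Phi''$ bounded, then $f=\Phi(\theta)$ satisfies
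\begin{multline}\label{eq:renorm}
df+\dv(b^\nu f)\,dt+\sum_j\dv(\sigma_jf)\,dB_j\\
=\Big((\ka+\nu)\Delta f-\big(\theta\Phi'(\theta)-\Phi(\theta)\big)\dv b^\nu-\nu\Phi''(\theta)|\nabla\theta|^2\Big)dt .
\end{multline}
\end{lemma}

\begin{proof}
Since $\sum_j|\sigma_j\cdot\nabla\theta|^2=2\ka|\nabla\theta|^2$ and $b^\nu$ is bounded, the equation is coercive in $H^1\subset L^2\subset H^{-1}$. To obtain \eqref{eq:renorm}, mollify in $x$, apply It\^o's formula pointwise, and remove the mollification using $\theta\in L^2_tH^1$.

If also $\Phi'(0)=0$, we may integrate \eqref{eq:renorm} over $\R^d$. The stochastic term vanishes, and we have the pathwise identity
\begin{equation}\label{eq:path}
\frac d{dt}\int\Phi(\theta)+\nu\int\Phi''(\theta)|\nabla\theta|^2=-\int\big(\theta\Phi'(\theta)-\Phi(\theta)\big)\dv b^\nu .
\end{equation}
Approximating $\Phi(\theta)=\theta_-^2$ gives $\theta\geq0$. Approximating $\Phi(\theta)=\theta_+^n$ and letting $n\to\infty$ gives $\theta^t\leq e^{3A_0t}\leq2$. The case $n=2$ gives the gradient bound.

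Testing \eqref{eq:visc} against $\jp{\delta x}^{-d-1}$ and letting $\delta\to0$ shows that mass is conserved. Finally, test against $\psi=\jp{x}^4\jp{\delta x}^{-d-5}$. Uniformly in $\delta\leq1$, we have $|\Delta\psi|\leq C\psi$ and $|\nabla\psi|\leq C\psi/\jp{x}\leq C\psi^{3/4}$. By \eqref{eq:b} and Young's inequality, the drift of $\jp{\theta,\psi}$ is at most $C(1+\ka)\jp{\theta,\psi}+C\mu(\rho)$. By \eqref{eq:iso}, its quadratic variation has density at most $C\ka\jp{\theta,\psi}^2$. The inequalities of Doob and Gr\"onwall give \eqref{eq:mom} as $\delta\to0$.
\end{proof}

To compare solutions, we need a norm that also controls the long-range part of $K$. Fix a smooth radial $\chi$ with $\indic_{B(0,1)}\leq\chi\leq\indic_{B(0,2)}$, and put $e(\xi)=|\xi|^{-\ga}\chi(\xi)$. For $w$ with $\|w\|_*<\infty$ and $\int w=0$, define
\[
\|w\|_X^2=\|w\|_{H^{-1}}^2+(2\pi)^{-d}\int e(\xi)|\hat w(\xi)|^2d\xi .
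\]
This is finite, since $\hat w(\xi)=O(|\xi|)$ and
\begin{equation}\label{eq:locint}
|\xi|^{2-\ga}\in L^1_{\rm loc}(\R^d).
\end{equation}
The Fourier transform of $K$ is a constant multiple of $\xi|\xi|^{-\ga}$, understood as a principal value. Split $K=K_\flat+K_\sharp$ with $\hat K_\flat=\chi\hat K$. Cauchy--Schwarz, \eqref{eq:locint} and $\ga\geq2$ give
\begin{equation}\label{eq:Ksplit}
\|K_\flat\ast w\|_{W^{1,\infty}}+\|K_\sharp\ast w\|_2\leq C\|w\|_X,\qquad\|K_\sharp\ast\rho\|_{H^1}\leq C\|\rho\|_2 .
\end{equation}

\begin{lemma}\label{lem:stab}
Let $b$ be the velocity of a coefficient $\rho$ of size $R$, and let $\tau\leq T$ be a stopping time. Suppose that $w$ is adapted and uniformly bounded in $L^1\cap L^\infty$, that $\E\sup_{t\le\tau}\mu(w^t)^2<\infty$, and that on $[0,\tau]$
\[
dw+\dv(bw+h)\,dt+\sum_j\dv(\sigma_jw)\,dB_j=\ka\Delta w\,dt,\qquad w^0=0 .
\]
Then, with $C$ depending also on $R,T,\ka,\ell$,
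\begin{equation}\label{eq:stab1}
\E\|w^{t\wedge\tau}\|_{H^{-1}}^2\leq C\,\E\int_0^{t\wedge\tau}\|h\|_2^2\,dt' .
\end{equation}
If in addition $\int w=0$, then
\begin{equation}\label{eq:stab2}
\E\|w^{t\wedge\tau}\|_X^2\leq C\,\E\int_0^{t\wedge\tau}\big(\|h\|_1^2+\|h\|_2^2\big)dt' .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the right-hand sides are finite. Put $\varphi=G_1w$. By It\^o's formula in $L^2\subset H^{-1}\subset H^{-2}$, the drift of $\|w\|_{H^{-1}}^2$ is $-\Dc_1(w)+2\jp{bw+h,\nabla\varphi}$. Since $w=\varphi-\Delta\varphi$, integration by parts gives
\[
\jp{bw,\nabla\varphi}=\int\nabla b:(\nabla\varphi\otimes\nabla\varphi)-\frac12\int\big(\varphi^2+|\nabla\varphi|^2\big)\dv b .
\]
By \eqref{eq:b} and Sobolev embedding, this is at most $C\|w\|^2_{H^{-1+d/(2p)}}$. We have $-1+d/(2p)<-\al$. Interpolation and Lemma \ref{lem:diss} therefore bound the drift by $C\|w\|_{H^{-1}}^2+\|h\|_2^2$, and \eqref{eq:stab1} follows from Gr\"onwall's inequality.

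For \eqref{eq:stab2}, define $u$ by $\hat u=i\xi e\hat w$. It is a constant multiple of $K_\flat\ast w$. Apply It\^o's formula to each $|\hat w(\xi)|^2$, discard the negative contribution of $\ka\Delta$, and integrate against $e$. By \eqref{eq:iso}, the drift of the second term of $\|w\|_X^2$ is at most
\[
2\jp{bw+h,u}+C\iint e(\xi)|\xi|^2q(k)|\hat w(\xi+k)|^2dk\,d\xi .
\]
For $|\xi|\leq2$ we have $q(k)\leq C\jp{\xi+k}^{-2}$, so the double integral is at most $C\|w\|_{H^{-1}}^2$. By \eqref{eq:Ksplit},
\[
|\jp{h,u}|\leq C\|h\|_1\|w\|_X,\qquad|\jp{(K_\sharp\ast\rho)w,u}|\leq\|w\|_{H^{-1}}\|(K_\sharp\ast\rho)\cdot u\|_{H^1}\leq C\|w\|_X^2 .
\]
Write the remaining term in Fourier variables and symmetrize in the two factors of $w$. Since $|\hat\rho|\leq R$,
\[
|\jp{(K_\flat\ast\rho)w,u}|\leq C\iint_{|\xi|,|\zeta|\leq4}|\xi-\zeta|^{1-\ga}\,|\xi e(\xi)-\zeta e(\zeta)|\,|\hat w(\xi)||\hat w(\zeta)|\,d\xi\,d\zeta .
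\]
To justify this, first remove a small ball about the origin from $\hat K_\flat$. The resulting kernels are bounded by $C|x|$ and converge pointwise to $K_\flat$.

Set $\omega(\xi)=|\xi|^{-\ga/2}|\hat w(\xi)|\indic_{|\xi|\leq4}$, so that $\|\omega\|_2\leq C\|w\|_X$. If $\frac12\leq|\xi|/|\zeta|\leq2$, then $|\xi e(\xi)-\zeta e(\zeta)|\leq C|\xi-\zeta||\xi|^{-\ga}$, and the integrand is at most $C|\xi-\zeta|^{2-\ga}\omega(\xi)\omega(\zeta)$. Otherwise it is at most $C(|\xi||\zeta|)^{1-\ga/2}\omega(\xi)\omega(\zeta)$. By \eqref{eq:locint}, both regions contribute at most $C\|\omega\|_2^2$. Gr\"onwall's inequality gives \eqref{eq:stab2}.
\end{proof}

\subsection{Contraction mapping argument}
Let $\theta^0$ and $\rho$ be as in Lemma \ref{lem:visc}. The process $\theta_\nu$ solves the inviscid linear equation with the additional flux $h_\nu=(b^\nu-b)\theta_\nu-\nu\nabla\theta_\nu$. By \eqref{eq:b}, $\int|b|^4\theta_\nu^2\leq C(\mu(\theta_\nu)+\mu(\rho))$. Hence $\E\int_0^{T_0}\|h_\nu\|_2^2dt=O(\nu)$. By \eqref{eq:stab1}, $\theta_\nu^t$ converges in $L^2(\Omega;H^{-1})$ as $\nu\to0$, uniformly in $t$. Denote the limit by $\Tc\rho$.

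By linearity, $\Tc\rho$ solves \eqref{eq:visc} with $\nu=0$ and velocity $b$. The equation provides a version that is continuous in $H^{-2}$, and hence in $H^{-1}$ by the $L^2$ bound. The bounds $0\leq\Tc\rho\leq2$ and \eqref{eq:mom} pass to the limit by lower semicontinuity, and the moment bound preserves the mass.

\begin{proof}[Proof of Proposition \ref{prop:lwp}]
First let $\theta^0$ be normalized. Consider the coefficients on $[0,T_0]$ with $0\leq\rho\leq2$, $\int\rho=1$, and $\E\mu(\rho^t)^2\leq C_1e^{C_1t}$ for almost every $t$. They form a complete metric space for the distance
\[
\Big(\int_0^{T_0}e^{-\Lambda t}\,\E\|\rho_1^t-\rho_2^t\|_X^2\,dt\Big)^{1/2},
\]
and $\Tc$ maps this space into itself. The difference $w=\Tc\rho_1-\Tc\rho_2$ satisfies the equation of Lemma \ref{lem:stab} with $b=K\ast\rho_1$ and $h=(\Tc\rho_2)\,K\ast(\rho_1-\rho_2)$. By \eqref{eq:Ksplit}, $\|h\|_1+\|h\|_2\leq C\|\rho_1-\rho_2\|_X$. Thus \eqref{eq:stab2} makes $\Tc$ a contraction for large $\Lambda$. Its fixed point solves \eqref{eq:spde} on $[0,T_0]$ and is bounded by $2$.

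Next, take two solutions with the same datum. Both conserve mass, as one sees by testing with cutoffs. Stop them when either $\|\cdot\|_*$ norm exceeds a large constant. The same estimate and Gr\"onwall's inequality show that they agree. This proves pathwise uniqueness.

For a general datum, put $\tau_0=0$. Given the solution up to $\tau_n$, let $H_n$ be the least integer power of $2$ with $H_n\geq\|\theta^{\tau_n}\|_\infty$. Use \eqref{eq:rescale} to continue the solution up to $\tau_{n+1}=\tau_n+\ts(H_n)$. Let $T^*=\lim\tau_n$. If $T^*<\infty$, then $H_n\to\infty$, which is (a). Part (b) follows from (a) and uniqueness. Part (c) follows from (b) and the normalized case.
\end{proof}

\section{Global existence}\label{sec:glob}

\subsection{Decay of the supremum norm}
Over the time interval of Proposition \ref{prop:lwp}(c), the bound on the solution at worst doubles. We now show that it is usually halved if $\la$ is large.

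\begin{prop}\label{prop:half}
There is $C_0=C_0(d,a,\al)\ge1$ such that the solution with normalized datum satisfies
\[
\P\big(\|\theta^{T_0}\|_\infty>\tfrac12\big)\leq C_0\la^{-(1-\al)/(4d)} .
\]
\end{prop}

We may assume $\la\geq1$. The solution is the limit of the solutions of \eqref{eq:visc}, with itself as coefficient, and the set $\{\|\cdot\|_\infty>\frac12\}$ is open in $H^{-1}$. It therefore suffices to prove the bound for \eqref{eq:visc}, uniformly in $\nu$. In this subsection we write $\theta,b$ for $\theta_\nu,b^\nu$. No constant will depend on $\ka$, $\ell$ or $\mu(\theta^0)$.

\begin{lemma}\label{lem:level}
Either let $f=(\theta-k)_+$ and $v^t=|\{\theta^t>k\}|$ with $0<k<1$, or let $f=\theta$ and $v\equiv1$. For $t_1\leq t_2\leq T_0$ and any stopping time $\tau\leq T_0$,
\begin{gather}
\|f^{t_2}\|_2^2\leq\|f^{t_1}\|_2^2+C\int_{t_1}^{t_2}v\,dt,\label{eq:lev1}\\
\la\,\E\Big[\indic_{\tau>t_1}\int_{t_1}^\tau[f]^2dt\Big]\leq C\,\E\Big[\indic_{\tau>t_1}\Big(\|f^{t_1}\|_2^2+\int_{t_1}^\tau v\,dt\Big)\Big].\label{eq:lev2}
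\end{gather}
\end{lemma}

\begin{proof}
In both cases $\|f\|_2^2\leq4v$, and \eqref{eq:lev1} follows from \eqref{eq:path}.

For \eqref{eq:lev2} in the first case, approximate $(\cdot-k)_+$ by smooth convex functions $\Phi$ that vanish on $(-\infty,k]$ and have $\Phi'\leq1$. Then $0\leq\theta\Phi'-\Phi\leq2\cdot\indic_{\theta>k}$. In the second case $\theta\Phi'-\Phi=0$. Apply It\^o's formula to $\jp{f,G_Nf}$, with $f=\Phi(\theta)$, after convolving \eqref{eq:renorm} with a nonnegative mollifier. Because $G_Nf\geq0$, the term containing $\Phi''$ has a favorable sign, as does the term $\nu\Delta f$. Discarding both and removing the mollifier, we obtain
\[
d\jp{f,G_Nf}+\Dc_N(f)\,dt\leq\big(2\jp{bf,\nabla G_Nf}+Cv\big)dt+d\Mc_N ,
\]
where $\Mc_N$ is a martingale by \eqref{eq:iso}. The kernel $\nabla G_N$ is odd, and $|b(x)-b(y)|\leq C|x-y|^{1-d/p}$ by \eqref{eq:b} and Morrey's inequality. Hence
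\[
2\jp{bf,\nabla G_Nf}=\iint\big(b(x)-b(y)\big)\cdot\nabla G_N(x-y)f(x)f(y)\leq CN^{d/p}\|f\|_2^2\leq CN^sv .
\]
Integrate from $t_1$ to $\tau$ on the event $\{\tau>t_1\}\in\F^{t_1}$, take expectations, and use $0\leq\jp{f,G_Nf}\leq\|f\|_2^2$. Pass to the limit in $\Phi$, multiply by $N^{-2s}$, and sum over dyadic $N$. Lemma \ref{lem:diss} gives \eqref{eq:lev2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
Put $\ep=2s/d=(1-\al)/d\leq\frac12$, and define
\begin{gather*}
k_n=\tfrac12-2^{-n-2},\qquad t_n=(1-2^{-n})T_0,\qquad f_n=(\theta-k_n)_+,\\
v_n=|\{\theta>k_n\}|,\qquad Y_n=\int_{t_n}^{T_0}v_n\,dt .
\end{gather*}

We first show that $Y_0$ is small. For $0<\delta\leq1$, splitting at frequency $\delta$ gives $\|\theta\|_2^2\leq C\delta^d\|\theta\|_1^2+C\delta^{-2}[\theta]^2$. By \eqref{eq:lev2}, $\E\int_0^{T_0}[\theta]^2dt\leq C/\la$. Taking $\delta=\la^{-1/4}$, we find
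\begin{equation}\label{eq:Y0}
\E Y_0\leq16\,\E\int_0^{T_0}\|\theta\|_2^2\,dt\leq C\la^{-1/2}.
\end{equation}

Next we derive a recursion. Averaging \eqref{eq:lev1} over initial times in $[t_n,t_{n+1}]$ gives
\begin{equation}\label{eq:sup}
\|f_n^t\|_2^2\leq C2^n\int_{t_n}^tv_n\,dt'\leq C2^nY_n\qquad(t_{n+1}\leq t\leq T_0).
\end{equation}
Given a number $y_n>0$, let $\tau$ be the first time that $\int_{t_n}^tv_n$ exceeds $y_n$, or $T_0$ if there is none. Apply \eqref{eq:lev2} on $[t_{n+1},\tau]$, and use the first inequality in \eqref{eq:sup} at time $t_{n+1}$. Since $\tau=T_0$ when $Y_n\leq y_n$,
\begin{equation}\label{eq:Hs}
\E\Big[\indic_{Y_n\leq y_n}\int_{t_{n+1}}^{T_0}\|f_n\|_{H^s}^2dt\Big]\leq C2^ny_n .
\end{equation}
The inequalities of Chebyshev and Gagliardo--Nirenberg give
\[
v_{n+1}\leq C8^n\|f_n\|_{2+2\ep}^{2+2\ep}\leq C8^n\|f_n\|_2^{2\ep}\|f_n\|_{H^s}^2 .
\]
With \eqref{eq:sup} and \eqref{eq:Hs}, this yields $\E[\indic_{Y_n\leq y_n}Y_{n+1}]\leq C32^ny_n^{1+\ep}$.

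Choose $y_n=\la^{-1/4}64^{-n/\ep}$. By Markov's inequality and \eqref{eq:Y0},
\[
\P(Y_0>y_0)\leq C\la^{-1/4},\qquad\P(Y_n\leq y_n,\ Y_{n+1}>y_{n+1})\leq C2^{-n}\la^{-\ep/4}.
\]
So outside an event of probability at most $C\la^{-\ep/4}$, we have $Y_n\leq y_n$ for all $n$. In that case \eqref{eq:sup} gives $\|(\theta^{T_0}-\frac12)_+\|_2^2\leq C2^ny_n\to0$.
\end{proof}

\subsection{Proof of the global existence statements}
We follow the solution in steps. Step $n$ starts at a stopping time $\tau_n<T^*$, with an $\F^{\tau_n}$-measurable level $H_n\geq\|\theta^{\tau_n}\|_\infty$, and ends at $\tau_{n+1}=\tau_n+\ts(H_n)$. Here $\tau_0=0$, and $\tau_n,H_n$ will take countably many values. By Proposition \ref{prop:lwp}(c), $\tau_{n+1}<T^*$ and $\theta\leq2H_n$ during the step. Say that the step \emph{fails} if $\|\theta^{\tau_{n+1}}\|_\infty>H_n/2$. Proposition \ref{prop:half} and the scaling \eqref{eq:rescale} give
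\begin{equation}\label{eq:fail}
\P(\text{step $n$ fails}\mid\F^{\tau_n})\leq\pi(H_n),\qquad\pi(H):=C_0\la(H)^{-(1-\al)/(4d)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and of the first half of (iii)]
By \eqref{eq:scales}, $\la(H)\sim\ka\ell^{-2\al}M^{-1}r(H)^{2\al-a}$ as $H\to\infty$. In case (i), for any $\pi_*\in(0,\frac1{16}]$ we can therefore choose $H_*\geq\|\theta^0\|_\infty$ such that $\pi(H)\leq\pi_*$ for all $H\geq H_*$. In case (iii) the same holds with $\pi_*=\frac1{16}$, if $M_-$ is small enough.

Start with $H_0=H_*$. Put $H_{n+1}=2H_n$ if step $n$ fails, and $H_{n+1}=\max\{H_n/2,H_*\}$ otherwise. Divide the steps into excursions, a new one beginning whenever $H_n=H_*$. If an excursion has more than $j$ steps, then at least half of its first $j$ steps fail. By \eqref{eq:fail} and a union bound, this has conditional probability at most $(4\pi_*)^{j/2}$, given the past at the start of the excursion. Hence all excursions are finite, and there are infinitely many. Each lasts at least $\ts_*=\ts(H_*)$, so $T^*=\infty$ almost surely.

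For the moment bound, fix $t$ and consider the excursion in progress at time $t$. If $\|\theta^t\|_\infty>2^jH_*$, it has more than $j$ steps. If it began in $(t-(i+1)\ts_*,t-i\ts_*]$, it has more than $i$ steps, since no step is longer than $\ts_*$. At most one excursion begins in each such interval. Therefore
\[
\P\big(\|\theta^t\|_\infty>2^jH_*\big)\leq\sum_{i\geq0}(4\pi_*)^{\max\{i,j\}/2}\leq(j+2)(4\pi_*)^{j/2}.
\]
In case (i), $\pi_*$ is arbitrarily small, so every moment is bounded uniformly in $t$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:sing}]
Let $H_0=\|\theta^0\|_\infty$ and $\pi_*=\pi(H_0)$, noting that $\la(H_0)=\la_0$. We may assume $\pi_*\leq\frac1{16}$. Since $a\leq0$, we have $\pi(H)\leq\pi_*$ for $H\leq H_0$. Double the level after a failure and halve it otherwise.

Suppose that $n$ is the first index for which more than $n/3$ of the first $n$ steps fail. Then all these steps start at levels at most $H_0$. By \eqref{eq:fail}, the probability that such an $n$ exists is at most
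\[
\sum_{n\geq1}2^n\pi_*^{\lfloor n/3\rfloor+1}\leq14\pi_* .
\]
If there is none, then $H_n\leq2^{-n/3}H_0$ for all $n$. Thus $\tau_n\to\infty$, and $\|\theta^t\|_\infty\leq2^{1-n/3}H_0$ on $[\tau_n,\tau_{n+1}]$.
\end{proof}

\section{Finite-time blow-up}\label{sec:blow}
For $t<T^*$ define the pair moments
\[
I_n=\iint|x-y|^n\theta^t(x)\theta^t(y)\,dx\,dy .
\]
In particular $I_0=M^2$. When $a>0$ we write $U=I_{2-a}$. Below, $\Mc$ denotes a continuous local martingale on $[0,T^*)$ that may change from line to line. The main step is the following.

\begin{prop}\label{prop:chance}
Let $2-d\leq a<2\al$. For every $L>0$ there is $\pi_L>0$, depending only on $L,M$ and the parameters of the equation, such that for all $t\geq0$,
\[
\P(T^*<\infty\mid\F^t)\geq\pi_L\qquad\text{on the event }\{t<T^*,\ I_2^t\leq L\}.
\]
\end{prop}

\subsection{A virial inequality}

\begin{lemma}\label{lem:virial}
Let $0<a<2$. On $[0,T^*)$,
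\begin{align}
dU&\leq\big(-cM^3+C\ka\ell^{-2\al}I_{2\al-a}\big)dt+d\Mc,\label{eq:virU}\\
dI_4&\leq\big(-cMI_{2+a}+C\ka I_2\big)dt+d\Mc.\label{eq:vir4}
\end{align}
\end{lemma}

\begin{proof}
For even $\phi\in C_c^\infty$, It\^o's formula shows that the drift of $\jp{\theta,\phi\ast\theta}$ is
\[
\iint\big(\Q(0)-\Q(x-y)\big):\nabla^2\phi(x-y)\,\theta(x)\theta(y)+2\iiint\nabla\phi(x_1-x_2)\cdot K(x_1-x_3)\prod_{i=1}^3\theta(x_i).
\]
Truncation and mollification extend this to $\phi(z)=|z|^n$ for $n\in\{2-a,4\}$. Indeed $\phi\in W^{2,1}_{\rm loc}$, the solution is bounded, and no term requires more than its fourth moment. By \eqref{eq:tail}, the double integral gives the positive terms in \eqref{eq:virU} and \eqref{eq:vir4}.

Average the triple integral over permutations of $x_1,x_2,x_3$. Let the triangle with these vertices have sides $l_1\geq l_2\geq l_3$, with opposite angles $\vartheta_1\geq\vartheta_2\geq\vartheta_3$. The second term becomes $-\frac n3\iiint S\prod_i\theta(x_i)$, where
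\begin{gather*}
S=g(l_2,l_3)\cos\vartheta_1+g(l_1,l_3)\cos\vartheta_2+g(l_1,l_2)\cos\vartheta_3,\\
g(l,l')=l^{n-1}l'^{\,a-1}+l'^{\,n-1}l^{a-1}=2(ll')^{\frac{n+a-2}2}\cosh\Big(\frac{n-a}2\log\frac l{l'}\Big).
\end{gather*}
Since $n+a-2\geq0$, the function $g(l,l')$ is nondecreasing in $l\geq l'$. Hence $g(l_1,l_3)\geq g(l_2,l_3)$. Also $\cos\vartheta_2\geq0$ and $\cos\vartheta_1+\cos\vartheta_2\geq0$, so the first two terms of $S$ have nonnegative sum. Finally, $\vartheta_3\leq\pi/3$ and $l_2\geq l_1/2$ give
\[
S\geq\tfrac12g(l_1,l_2)\geq c\,l_1^{n+a-2}\geq c|x_1-x_2|^{n+a-2}.
\]
The second term is therefore at most $-cMI_{n+a-2}$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $0<a<2\al$. There is $u_*>0$, depending on $M$ and the parameters, such that for every stopping time $\tau$,
\[
\P(T^*<\infty\mid\F^\tau)\geq\tfrac12\qquad\text{on the event }\{\tau<T^*,\ U^\tau\leq u_*\}.
\]
\end{lemma}

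\begin{proof}
By Jensen's inequality, $I_{2\al-a}\leq M^2(U/M^2)^{(2\al-a)/(2-a)}$. Choose $u_*$ so that the drift in \eqref{eq:virU} is at most $-cM^3/2$ whenever $U\leq2u_*$. Let $\tau'$ be the first time after $\tau$ at which $U=2u_*$, or $T^*$ if there is none. On $[\tau,\tau')$, the process $U^t+\frac c2M^3(t-\tau)$ is a nonnegative local supermartingale starting at or below $u_*$. Hence $\tau'<\infty$ almost surely, and $U$ reaches $2u_*$ with conditional probability at most $\frac12$. On the complementary event, $T^*=\tau'<\infty$.
\end{proof}

\subsection{Switching off the noise}

\begin{proof}[Proof of Proposition \ref{prop:chance}]
Condition on an arbitrary event of $\F^t$ contained in $\{t<T^*,I_2^t\leq L\}$, and shift time so that $t=0$. Partition according to the unit cube containing the center of mass. Since the law of $W$ is translation invariant, we may assume that $V=\int|x|^2\theta\,dx$ satisfies $V^0\leq L':=L/(2M)+dM$. In this proof, constants may depend on $L$, $M$ and all parameters already chosen.

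\emph{Step 1: the time horizon.} Put $R=8(L'+1)$. There is $\iota>0$ such that $I_a\geq\iota$ whenever $V\leq R$ and, if $a>0$, also $U\geq u_*$. For $a\leq0$, this follows from Jensen's inequality and $I_2\leq2MV$. For $a>0$, it follows by integrating $|z|^{2-a}\leq\eta(1+|z|^2)+C_\eta|z|^a$ with $\eta$ small. Put $T=16(L'+1)/\iota$.

\emph{Step 2: the modes.} Let $\psi_0=|x|^2$ and $\mathcal L_j=\sigma_j\cdot\nabla$. We claim that the basis can be chosen with Schwartz elements $\sigma_1,\dots,\sigma_J$ such that
\begin{equation}\label{eq:A}
\mathcal A:=\ka\Delta-\frac12\sum_{j\leq J}\mathcal L_j^2\qquad\text{satisfies}\qquad|\mathcal A\psi_0|\leq\frac{\jp{x}^2}{4T(M+R)} .
\end{equation}
Split the reproducing kernel Hilbert space orthogonally at frequency $|k|=N$. The high frequencies contribute $2\ka_N\I$ to $\Q(0)$, where $\ka_N\to0$ as $N\to\infty$. The low-frequency subspace has an orthonormal basis $(\sigma_j)_{j\geq1}$ of Schwartz fields. These fields are divergence free, so $\frac12\sum_j\mathcal L_j^2=(\ka-\ka_N)\Delta$. Thus
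\[
\mathcal A\psi_0=2d\ka_N+\sum_{j>J}\big(|\sigma_j|^2+x\cdot(\sigma_j\cdot\nabla\sigma_j)\big).
\]
The sum $\sum_j(|\sigma_j|^2+|\nabla\sigma_j|^2)$ is finite and independent of $x$. By Dini's theorem its tails tend to zero locally uniformly. Hence the sum over $j>J$ in the last display, divided by $\jp{x}^2$, tends to zero uniformly on $\R^d$. Choosing first $N$ and then $J$ large gives \eqref{eq:A}. Complete $\sigma_1,\dots,\sigma_J$ to a basis of the whole space.

\emph{Step 3: the change of measure.} Let $z=(B_1,\dots,B_J)$. For $\Lambda>0$ define
\[
\frac{d\tilde\P}{d\P}=\exp\Big(-\Lambda\int_0^Tz\cdot dz-\frac{\Lambda^2}2\int_0^T|z|^2dt\Big)\leq e^{\Lambda JT/2}.
\]
The bound follows from $\int_0^tz\cdot dz=\frac12(|z^t|^2-Jt)$, which also shows that the exponential is a true martingale. By Girsanov's theorem, under $\tilde\P$ we have $dz=-\Lambda z\,dt+d\tilde B$ with $\tilde B$ a Brownian motion, and the other $B_j$ remain Brownian. Each coordinate of $z^t$ is centered Gaussian with variance at most $1/(2\Lambda)$. Consequently, for fixed $\delta>0$,
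\begin{equation}\label{eq:OU}
\tilde\E\int_0^T\big(|z|+\Lambda|z|^3\big)dt\leq C\Lambda^{-1/2},\qquad\tilde\P\Big(\sup_{t\leq T}|z^t|\geq\delta\Big)\leq C\delta^{-4}\Lambda^{-1}.
\end{equation}
The second bound comes from It\^o's formula for $|z|^4$.

\emph{Step 4: the test function.} With all indices at most $J$, set
\[
\psi(x,z)=\psi_0-\sum_jz_j\mathcal L_j\psi_0+\frac12\sum_{i,j}z_iz_j\mathcal L_i\mathcal L_j\psi_0 .
\]
The corrections are Schwartz functions of $x$. Fix $\delta\in(0,1]$ so that $\nabla_x^2\psi\geq\I$ and $|\psi-\psi_0|\leq1/(2M)$ for $|z|\leq\delta$. A direct computation gives
\[
\psi_k:=(\mathcal L_k+\partial_{z_k})\psi=\frac12\sum_jz_j(\mathcal L_j\mathcal L_k-\mathcal L_k\mathcal L_j)\psi_0+\frac12\sum_{i,j}z_iz_j\mathcal L_k\mathcal L_i\mathcal L_j\psi_0
\]
for $1\le k\le J$. The coefficients of the linear term are antisymmetric in $j,k$. Hence, uniformly in $x$ and $|z|\leq\delta$,
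\begin{equation}\label{eq:corr}
\Big|\sum_kz_k\psi_k\Big|\leq C|z|^3,\qquad\Big|\sum_k(\mathcal L_k+\partial_{z_k})\psi_k\Big|+|\mathcal A(\psi-\psi_0)|\leq C|z| .
\end{equation}
By It\^o's formula, the $\tilde\P$-drift of $\jp{\theta^t,\psi(\cdot,z^t)}$ is
\[
\Big\langle\theta,\ (K\ast\theta)\cdot\nabla\psi+\mathcal A\psi+\frac12\sum_k(\mathcal L_k+\partial_{z_k})\psi_k-\Lambda\sum_kz_k\psi_k\Big\rangle .
\]
By convexity of $\psi$, the first term satisfies
\[
\jp{\theta,(K\ast\theta)\cdot\nabla\psi}=-\frac12\iint\big(\nabla\psi(x)-\nabla\psi(y)\big)\cdot(x-y)|x-y|^{a-2}\theta(x)\theta(y)\leq-\frac12I_a .
\]

\emph{Step 5: conclusion.} Let $\tau$ be the least of $T$, $T^*$, and the first times at which $V=R$, $|z|=\delta$, or (if $a>0$) $U\leq u_*$. By Step 1, \eqref{eq:A} and \eqref{eq:corr}, the drift before $\tau$ is at most
\[
-\frac\iota2+\frac1{4T}+C\big(|z|+\Lambda|z|^3\big),
\]
with $C$ independent of $\Lambda$. Using \eqref{eq:OU}, fix $\Lambda$ so large that the last term has expected integral at most $\frac14$, and that $|z|$ reaches $\delta$ by time $T$ with probability at most $\frac18$. For localizing times $\tau_n\uparrow T^*$, we obtain
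\[
\tilde\E\Big[V^{\tau\wedge\tau_n}+\frac\iota2(\tau\wedge\tau_n)\Big]\leq L'+\frac12+\frac14+\frac14=L'+1 .
\]
Let $n\to\infty$. By the choice of $R$ and $T$, the events $\{\tau<T^*,V^\tau=R\}$ and $\{\tau=T\}$ each have $\tilde\P$-probability at most $\frac18$. So with $\tilde\P$-probability at least $\frac12$, either $\tau=T^*\leq T$, or $a>0$, $\tau<T^*$ and $U^\tau\leq u_*$. This event has $\P$-probability at least $\frac12e^{-\Lambda JT/2}$. By Lemma \ref{lem:small}, the proposition holds with $\pi_L=\frac14e^{-\Lambda JT/2}$.
\end{proof}

\subsection{Proof of the blow-up statements}
Proposition \ref{prop:chance} at $t=0$ gives the last assertion of Theorem \ref{thm:sing}.

\begin{proof}[Proof of the second half of Theorem \ref{thm:main}(iii)]
If $a=2\al$, the drift in \eqref{eq:virU} is $-cM^3+C\ka\ell^{-a}M^2$. For $M>M_+\ka\ell^{-a}$ with $M_+=2C/c$, it is at most $-cM^3/2$. Since $U\geq0$, we get $\E T^*\leq2U^0/(cM^3)<\infty$.
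\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Since $a>0$, we have $I_2\leq\eta I_{2+a}+C_\eta M^2$ for every $\eta>0$. Thus \eqref{eq:vir4} gives $dI_4\leq(C'-I_2)\,dt+d\Mc$ for a deterministic constant $C'$. It follows that $\E\int_0^{t\wedge T^*}I_2\,dt'\leq I_4^0+C't$. By Fatou's lemma,
\[
\E\Big[\indic_{T^*=\infty}\liminf_{t\to\infty}\frac1t\int_0^tI_2\,dt'\Big]\leq C' .
\]
The process $I_2$ is continuous, because $\theta$ is weakly continuous with locally bounded fourth moment. Hence, almost surely on $\{T^*=\infty\}$, there are an integer $L$ and rational times $t_n\to\infty$ with $I_2^{t_n}\leq L$.

Proposition \ref{prop:chance} holds almost surely for all rational times and integers $L$ simultaneously. So the martingale $t\mapsto\P(T^*<\infty\mid\F^t)$ is at least $\pi_L>0$ along $(t_n)$. By L\'evy's zero--one law, this martingale converges to $\indic_{T^*<\infty}$, which is zero on $\{T^*=\infty\}$. Therefore $\P(T^*=\infty)=0$.
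\end{proof}

\end{document}
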